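# Ergodicity of discrepancy cocycles over toral translations in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every measurable set $\Omega\subset\mathbb T^d$ and almost every $\alpha$, the cylindrical cascade generated by the discrepancy of the sequence $x+n\alpha$ relative to $\Omega$ is ergodic. The same holds jointly for any number of polytopes, and for $r$ convex bodies when $(d-1)/2d<1/r$. For a ball and a badly approximable $\alpha$ we determine exactly when ergodicity holds. We also prove ergodicity for integrable power singularities over every irrational circle rotation.

## 1. Introduction

Let $m$ be Haar measure on $\mathbb T^d$ and let $Tx=x+\alpha$. Call $\alpha$ *minimal* if $1,\alpha_1,\dots,\alpha_d$ are rationally independent. For $\varphi:\mathbb T^d\to\mathbb R^r$ of mean zero, put
$$S_n(x)=\sum_{k=0}^{n-1}\varphi(x+k\alpha),\qquad W_\alpha(x,t)=(x+\alpha,\ t+\varphi(x)).$$
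When $\varphi=1_\Omega-m(\Omega)$, the sum $S_n$ is the discrepancy of the Kronecker sequence relative to $\Omega$. The problem is to decide whether the cascade $W_\alpha$ is ergodic.

### Previous results

For an interval in the circle, Oren [O] solved the problem for every irrational $\alpha$, following work of Conze and Schmidt. The one-dimensional theory rests on the Denjoy–Koksma inequality, which fails for $d\ge2$.

For $d\ge2$, what is known for almost every $\alpha$ is *recurrence*. It holds for $r=1$ by Atkinson [A], and for any number of polytopes by Chevallier and Conze [CC1]. For $r$ analytic strictly convex bodies, the problem survey of Dolgopyat and Fayad [DF] singles out $(d-1)/2d<1/r$ as the range for recurrence.

Ergodicity for step functions was known in special cases.

- Conze and Frączek [CF, Theorem 3.6] treat products of one-dimensional step cocycles over rotations of bounded type.
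- Chevallier and Conze [CC2] treat certain discontinuous functions on $\mathbb T^2$ under bad approximability conditions. They note that their method does not easily extend to more general discontinuities. For the triangle $\{x<y\}$ they obtain ergodicity of compact extensions.

Both results concern null sets of $\alpha$. To my knowledge, ergodicity for almost every $\alpha$ was open even for a disc or a triangle in $\mathbb T^2$.

For unbounded functions on the circle, Fayad and Lemańczyk [FL] proved ergodicity for a logarithmic singularity and almost every $\alpha$. Berk, Frączek and Trujillo [BFT] reached certain antisymmetric slowly varying singularities. Their hypotheses exclude powers.

### New results

A *step function* here means any measurable function with finitely many values. No regularity of its level sets is assumed. We may suppose that it is Borel and takes each value on a set of positive measure. Let $V$ be its set of values and $H\subset\mathbb R^r$ the closed subgroup generated by $V$. The natural phase space of $W_\alpha$ is $\mathbb T^d\times H$, with Haar measure.

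**Theorem A.** *Let $d,r\ge1$ and let $\varphi:\mathbb T^d\to\mathbb R^r$ be a step function of mean zero. If $r\ge2$, assume that $\sum_k|\hat\varphi(k)|^p<\infty$ for some $p<r/(r-1)$. Then $W_\alpha$ is ergodic on $\mathbb T^d\times H$ for almost every $\alpha$.*

**Corollary.** *Let $\varphi=(1_{\Omega_j}-m(\Omega_j))_{j=1}^r$. Then $W_\alpha$ is ergodic on $\mathbb T^d\times H$ for almost every $\alpha$ in each of these cases:*

1. *$r=1$ and $\Omega_1$ is any measurable set;*
2. *$r$ is arbitrary and the $\Omega_j$ are polytopes;*
3. *$(d-1)/2d<1/r$ and the $\Omega_j$ have finite perimeter, as convex bodies do.*

In case 1, if $m(\Omega_1)$ is irrational then $H=\mathbb R$. Hopf's ratio ergodic theorem then shows that, for almost every $(\alpha,x)$ and all nondegenerate bounded intervals $I,J$,
$$\frac{\#\{n\le N:S_n(x)\in I\}}{\#\{n\le N:S_n(x)\in J\}}\longrightarrow\frac{|I|}{|J|}.$$

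"Almost every $\alpha$" cannot be replaced by "every minimal $\alpha$", since [CC1] contains transient polygonal examples. I do not treat convex bodies with $(d-1)/2d\ge1/r$. When that inequality is strict, Dolgopyat and Fayad ask whether the cascade is generically transient [DF, Question 30].

The next result is an analogue of Oren's theorem and gives explicit examples. Recall that $\alpha$ is *badly approximable* if $\operatorname{dist}(k\cdot\alpha,\mathbb Z)\ge c|k|^{-d}$ for all $k\in\mathbb Z^d\setminus\{0\}$. An example is $(2^{1/3},4^{1/3})$.

**Theorem B.** *Let $d\ge2$, let $B\subset\mathbb T^d$ be a ball of radius in $(0,1/2)$, and let $\varphi=1_B-m(B)$. Let $\alpha$ be badly approximable. Then $W_\alpha$ is ergodic on $\mathbb T^d\times H$ if and only if either $m(B)$ is rational or $1,\alpha_1,\dots,\alpha_d,m(B)$ are rationally independent.*

For singular functions no arithmetic condition is needed. Put $\psi_a(s)=s^{-a}$ for $a>0$, and $\psi_0(s)=-\log s$.

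**Theorem C.** *Let $\varphi:\mathbb T^d\to\mathbb R$ have mean zero and one of the following forms.*

1. *$d=1$ and $\varphi(x)=c_0\psi_a(x)+c_1\psi_b(1-x)+g(x)$ on $(0,1)$, where $0\le a,b<1$, $(c_0,c_1)\ne(0,0)$ and $g\in C^3[0,1]$.*
2. *$\varphi$ is smooth away from $0$, and $\varphi(x)-c_0\psi_a(|x|)$ is smooth near $0$, where $c_0\neq0$, $0\le a<d$, and $d-a$ is not an even integer.*

*Then $W_\alpha$ is ergodic on $\mathbb T^d\times\mathbb R$ for every minimal $\alpha$.*

### Method

The starting point is the mechanism of Frączek and Ulcigrai [FU, §5] for logarithmic cocycles over interval exchanges. They work at times when the Birkhoff sums are tight and isolate one visit to a singularity that dominates all the others. That visit makes the sums oscillate on short intervals, and the oscillation produces essential values.

We let the discontinuities of $\varphi$ play the role of the singularities. This needs two new ingredients.

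- Tightness is unavailable. An entropy argument (Lemma 3) replaces it by a matching of each of many points with later points of its orbit at nearly the same height.
- There is no renormalization with which to locate a dominant visit. A greedy choice of small translations (Lemma 5) isolates one jump, for an arbitrary measurable set.

The use of recurrence times in place of Denjoy–Koksma appears in [CF], [CR] and [CC2]. Pigeonholing entropy over scales and the pairwise independence of the points $x+k\alpha$ are both standard devices.

Throughout, $e(u)=\exp(2\pi iu)$, and $c,C$ are positive constants that may change from line to line.

## 2. Periods of invariant functions

Fix a minimal $\alpha$ and a measurable $\varphi$. Let $\operatorname{Per}=\operatorname{Per}(\alpha)$ be the set of $a\in\mathbb R^r$ such that $F(x,t+a)=F(x,t)$ almost everywhere, for every bounded measurable $W_\alpha$-invariant $F$ on $\mathbb T^d\times\mathbb R^r$. This is a closed subgroup. It equals Schmidt's group of essential values [S], but we use only the definition.

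Call $F$ *smoothed* if it is the convolution in $t$ of a bounded invariant function with a function in $C_c^\infty(\mathbb R^r)$. The functions $F_x=F(x,\cdot)$ are then uniformly bounded and uniformly Lipschitz. For $x$ in a $T$-invariant conull set $X_F$, the function $F_x$ is $\operatorname{Per}$-periodic and
$$F_{T^nx}(t+S_n(x))=F_x(t)\qquad(n\ge1,\ t\in\mathbb R^r).$$

For each $a$, the set of $x\in X_F$ with $F_x(\cdot+a)=F_x$ is $T$-invariant, hence null or conull. Using approximate identities, we obtain:

$(*)$ *If $a\notin\operatorname{Per}$, then some smoothed $F$ satisfies $F_x(\cdot+a)\ne F_x$ for almost every $x$.*

Put $\|u\|=\sup_t e^{-|t|}|u(t)|$, so that $\|u(\cdot+s)\|\le e^{|s|}\|u\|$. The map $x\mapsto e^{-|\cdot|}F_x$ is bounded and measurable into the separable Banach space $C_0(\mathbb R^r)$. So Lebesgue's differentiation theorem applies to it, and
$$\int\|F_{x+h}-F_x\|\,dx\to0\qquad(h\to0).\tag{1}$$

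**Lemma 1.** *If $x,y\in X_F$ and $S_n(y)-S_n(x)-a\in\operatorname{Per}$, then*
$$\|F_x(\cdot+a)-F_x\|\le\|F_y-F_x\|+e^{|S_n(x)|+|a|}\,\|F_{T^ny}-F_{T^nx}\|.$$

*Proof.* With $s=S_n(x)+a$ we have $F_x(t+a)=F_{T^nx}(t+s)$ and $F_y(t)=F_{T^ny}(t+s)$. Apply the triangle inequality. ∎

**Lemma 2.** *Let $\varphi$ be a step function of mean zero, let $v\in V$, and let $L$ be the closed group generated by $V-V$. Then $H/L$ is compact, and translation by $(\alpha,v)$ on $\mathbb T^d\times H/L$ is ergodic for almost every $\alpha$. If $V-V\subset\operatorname{Per}(\alpha)$, then $W_\alpha$ is ergodic on $\mathbb T^d\times H$ if and only if this translation is ergodic.*

*Proof.* The vector $v=\int(v-\varphi)\,dm$ lies in the real span of $L$. Hence so does $H$, and $H/L$ is compact.

The translation is ergodic unless $e(k\cdot\alpha)\chi(v)=1$ for some nontrivial character $(k,\chi)$. Since $v$ generates a dense subgroup of $H/L$, this forces $k\neq0$. Each of the countably many pairs $(k,\chi)$ therefore excludes a null set of $\alpha$.

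Let $F$ be a bounded invariant function on $\mathbb T^d\times H$. Choose a Borel section $\sigma$ of $\mathbb R^r\to\mathbb R^r/H$. Then $F(x,t-\sigma(t+H))$ is an invariant function on $\mathbb T^d\times\mathbb R^r$. If $L\subset\operatorname{Per}$, Fubini's theorem shows that $F$ is $L$-periodic. So the invariant functions are exactly the lifts of the invariant functions of the translation. ∎

## 3. Matching points at the same height

**Lemma 3.** *Let $T$ be an invertible measure-preserving map of a probability space $(Y,\mathbb P)$. Suppose the Birkhoff sums of $\varphi:Y\to\mathbb R^r$ satisfy*
$$\mathbb E|S_n|\le Cn^\theta\quad(n\ge1),\qquad\text{where }0\le\theta<1/r.\tag{2}$$
*Then there is $\varepsilon\in(0,1)$ with the following property. For infinitely many $N$ there are measurable weights $w_n\ge0$ on $Y$, indexed by $\varepsilon N<n<2N$, such that:*

- *(a) $\sum_nw_n\le1$ and $\sum_nw_n\circ T^{-n}\le1$;*
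- *(b) $w_n(y)>0$ implies $|S_n(y)|\le\sqrt r$;*
- *(c) $\sum_n\mathbb E\,w_n\ge\varepsilon$.*

*Proof.* Let $Q=[0,1)^r$. For $y\in Y$ consider the probability densities
$$p(t)=\frac1N\sum_{0\le i<N}1_Q(t-S_i(y)),\qquad q(t)=\frac1N\sum_{N\le j<2N}1_Q(t-S_j(y)).$$
Write $\operatorname{Ent}(p)=-\int p\log p\in[0,\log N]$ and $\mathcal H_N=\mathbb E\operatorname{Ent}(p)$.

We have $\operatorname{Ent}(p)\le-\int p\log g$ for every probability density $g$. Take $g(t)=c_rN^{-r\theta}\exp(-|t|/N^\theta)$. Then (2) gives
$$\mathcal H_N\le r\theta\log N+C.\tag{3}$$

The density $q$ at $y$ is a translate of the density $p$ at $T^Ny$, so $\mathbb E\operatorname{Ent}(q)=\mathcal H_N$. Also
$$\operatorname{Ent}\Big(\frac{p+q}2\Big)=\frac{\operatorname{Ent}(p)+\operatorname{Ent}(q)}2+\log2-\frac12\int\Big[p\log\Big(1+\frac qp\Big)+q\log\Big(1+\frac pq\Big)\Big],$$
where the integrand is zero if $pq=0$. Since $\log(1+u)\le\sqrt u$, we get
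$$\mathcal H_{2N}-\mathcal H_N\ge\log2-\mathbb E\int\sqrt{pq}.$$

Sum this over $N=1,2,4,\dots,2^k$ and compare with (3). It follows that $\mathbb E\int\sqrt{pq}\ge\gamma:=\frac12(1-r\theta)\log2$ for infinitely many $N$. For these $N$, Cauchy–Schwarz gives
$$\mathbb E\int\frac{pq}{p+q}\ge\frac{\gamma^2}2=:2\varepsilon .$$

For $0\le i<N\le j<2N$ define
$$u_{ij}(y)=\int_{(S_i(y)+Q)\cap(S_j(y)+Q)}\frac{dt}{N(p(t)+q(t))}.$$
Each row sum satisfies $\sum_ju_{ij}=\int_{S_i+Q}q/(p+q)\le1$. Likewise each column sum is at most $1$. The sum of all entries is $N\int pq/(p+q)$.

The entries with $j-i\le\varepsilon N$ lie in at most $\varepsilon N$ rows. So the other entries have expected sum at least $\varepsilon N$. For $\varepsilon N<n<2N$ put
$$w_n(y)=\frac1N\sum_{j-i=n}u_{ij}(T^{-i}y).$$
Invariance of $\mathbb P$ gives (c). The row bounds give $\sum w_n\le1$. Since $w_n(T^{-n}y)=\frac1N\sum_{j-i=n}u_{ij}(T^{-j}y)$, the column bounds give the rest of (a). Finally, (b) follows from $(S_j-S_i)(T^{-i}y)=S_{j-i}(y)$. ∎

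## 4. An isolated jump is a period

Let $\nu$ be a Borel probability measure on the set of minimal vectors, and give $(\alpha,x)$ the law $\nu\times m$. For a Borel map $\ell$ from $\mathbb T^d$ to a finite set, put
$$\Delta(h)=\{u:\ell(u+h)\neq\ell(u)\}.$$

**Definition.** The map $\ell$ has *isolated jumps for $\nu$* if for every $\varepsilon\in(0,1)$ there is $M$ with the following property. For every $\eta>0$ and all large $N$, there are vectors $h_1,\dots,h_M$ of length at most $\eta$, and an event $G$ of probability at least $1-\varepsilon/2$, such that whenever $(\alpha,x)\in G$ and $\varepsilon N<n<2N$,
$$\#\{0\le k<n:\ x+k\alpha\in\Delta(h_i)\}=1\quad\text{for some }i\le M.\tag{4}$$

To verify (4) we use the disjoint sets $B_i=\Delta(h_i)\setminus\bigcup_{l<i}\Delta(h_l)$. Two conditions suffice:

- **(I1)** Some point $x+k\alpha$ with $0\le k<\varepsilon N$ lies in $\bigcup_iB_i$.
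- **(I2)** No $B_i$ contains $x+k\alpha$ for two values of $k\in[0,2N)$.

Indeed, given $n$, take the least $i$ such that $B_i$ is visited before time $n$. Since $B_i\subset\Delta(h_i)\subset B_1\cup\dots\cup B_i$, the set $\Delta(h_i)$ is visited exactly once before time $n$.

**Proposition 4.** *Let $\varphi$ be a step function satisfying (2) under $\nu\times m$. Suppose that $\pi\circ\varphi$ has isolated jumps for $\nu$ for every nonconstant map $\pi$ on $V$. Then $V-V\subset\operatorname{Per}(\alpha)$ for $\nu$-almost every $\alpha$.*

*Proof.* Only the partition of $V$ defined by $\pi$ matters, so there are finitely many $\pi$ to consider. Fix one and let $\ell=\pi\circ\varphi$.

Call $\alpha$ *$\pi$-good* if there are $c>0$, values $v,v'$ with $\pi(v)\ne\pi(v')$, and arbitrarily small vectors $h$, each admitting finitely many weights $w_n$ on $\mathbb T^d$ such that:

- the weights satisfy (a) and (b), and $\sum_n\int w_n\,dm\ge c$;
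- if $w_n(x)>0$, then exactly one $k\in[0,n)$ has $x+k\alpha\in\Delta(h)$, and for this $k$ we have $\varphi(x+k\alpha)=v$ and $\varphi(x+k\alpha+h)=v'$.

*Step 1: $\nu$-almost every $\alpha$ is $\pi$-good.* By exhaustion, it suffices to show that every Borel set $A$ with $\nu(A)>0$ contains a Borel set of positive measure consisting of $\pi$-good vectors.

The normalized restriction $\nu_A$ has bounded density with respect to $\nu$, so it satisfies both hypotheses. For isolated jumps, use $\varepsilon\nu(A)$ in place of $\varepsilon$. Apply Lemma 3 to the map $(\alpha,x)\mapsto(\alpha,x+\alpha)$ with measure $\nu_A\times m$. This gives $\varepsilon$, and the definition of isolated jumps then gives $M$.

For each integer $s\ge1$, take an $N$ from Lemma 3 that is large enough for $\eta=1/s$. Multiply the weights by $1_G$. Since $\sum w_n\le1$, their total mass remains at least $\varepsilon/2$.

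Give each remaining triple $(\alpha,x,n)$ a type $(i,v,v')$. Here $i$ is the least index satisfying (4), and $v,v'$ are the two values of $\varphi$ at the unique jump. Keep only the type of largest mass. This mass is at least $2c$, where $c=\varepsilon/(4M|V|^2)$. Passing to a subsequence, we may assume that $v,v'$ do not depend on $s$.

Let $f_s(\alpha)=\sum_n\int w_n(\alpha,x)\,dx$ for the retained weights. Then $0\le f_s\le1$ and $\int f_s\,d\nu_A\ge2c$, so $\nu_A(f_s\ge c)\ge c$. Hence the set where $f_s\ge c$ for infinitely many $s$ has $\nu_A$-measure at least $c$. All its points are $\pi$-good.

*Step 2: conclusion.* Let $\alpha$ be $\pi$-good for every nonconstant $\pi$, and suppose $V-V\not\subset\operatorname{Per}(\alpha)$. Take $\pi$ to be reduction modulo $\operatorname{Per}(\alpha)$. Then $a=v'-v\notin\operatorname{Per}$. By $(*)$, some smoothed $F$ has
$$D(x):=\|F_x(\cdot+a)-F_x\|>0\quad\text{for almost every }x.$$

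If $w_n(x)>0$, then one term of $S_n(x+h)-S_n(x)$ equals $a$ and all the others lie in $\operatorname{Per}$. Put $g_h(x)=\|F_{x+h}-F_x\|$ and $K=e^{\sqrt r+|a|}$. For almost every such $x$, Lemma 1 and (b) give
$$D(x)\le g_h(x)+Kg_h(T^nx).$$
Multiply by $w_n(x)$, sum over $n$ and integrate. By (a),
$$\int D\sum_nw_n\,dm\le(1+K)\int g_h\,dm.$$

Choose $\kappa>0$ with $m(D<\kappa)\le c/2$. The left side is at least $\kappa c/2$. The right side tends to $0$ as $h\to0$, by (1). This is a contradiction. ∎

## 5. Proof of Theorem A and the Corollary

**Lemma 5.** *Every Borel map $\ell$ from $\mathbb T^d$ to a finite set that is not almost everywhere constant has isolated jumps for $\nu=m$.*

*Proof.* Given $\varepsilon$, choose $M$ with $(\varepsilon^{-1}+2)M^{-1/3}\le\varepsilon/2$, and put $\delta=M^{-2/3}$.

Given $\eta$, there is $h_*\in\mathbb R^d$ with $|h_*|\le\eta$ and $m(\Delta(h_*))>0$. Otherwise $\ell$ would be invariant under all small translations, hence under all translations, and so constant. Let $N\ge M\delta/m(\Delta(h_*))$.

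We choose $h_1,\dots,h_M$ successively on the segment $[0,h_*]$ so that
$$m(B_i)=\delta/N\qquad(1\le i\le M).$$
To see that this is possible, consider
$$h\longmapsto m\Big(\Delta(h)\setminus\bigcup_{l<i}\Delta(h_l)\Big).$$
This function is continuous, because $m(\Delta(h)\triangle\Delta(h'))\le m(\Delta(h-h'))\to0$ as $h'\to h$. It vanishes at $0$. At $h_*$ it is at least $m(\Delta(h_*))-(i-1)\delta/N\ge\delta/N$. The intermediate value theorem gives $h_i$.

For $k\ne l$, the map $(\alpha,x)\mapsto(x+k\alpha,x+l\alpha)$ is a surjective endomorphism of $\mathbb T^{2d}$. So the points $x+k\alpha$ are uniformly distributed and pairwise independent.

The number of visits to $\bigcup B_i$ at times $0\le k<\varepsilon N$ therefore has mean $\mu\ge\varepsilon M\delta$ and variance at most $\mu$. By Chebyshev's inequality, (I1) fails with probability at most $1/(\varepsilon M\delta)$. Condition (I2) fails with probability at most $M\binom{2N}2(\delta/N)^2\le2M\delta^2$. These bounds add up to $(\varepsilon^{-1}+2)M^{-1/3}\le\varepsilon/2$. ∎

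**Proof of Theorem A.** If $r=1$, take $p=2$. If $r\ge2$, increase $p$ if necessary so that $1<p<r/(r-1)$. In both cases $\hat\varphi\in\ell^p$, $1<p\le2$, and $\theta:=1-1/p<1/r$.

Let $D_n(u)=\sum_{k=0}^{n-1}e(ku)$. Since $|D_n(u)|\le\min(n,\operatorname{dist}(u,\mathbb Z)^{-1})$, we have $\int_0^1|D_n|^p\le Cn^{p-1}$. By Parseval's identity and $p\le2$,
$$\|S_n\|_{L^2(dx)}^p\le\sum_{k\ne0}|\hat\varphi(k)|^p\,|D_n(k\cdot\alpha)|^p.$$
Integrating in $\alpha$ gives $\mathbb E|S_n|\le Cn^\theta$.

By Lemma 5 and Proposition 4, $V-V\subset\operatorname{Per}(\alpha)$ for almost every $\alpha$. Lemma 2 completes the proof. ∎

**Proof of the Corollary.** Case 1 is immediate.

For case 2, it suffices to show $(\hat1_K(k))_{k\in\mathbb Z^d}\in\ell^p$ for every convex polytope $K\subset\mathbb R^d$ and every $1<p<\infty$. Take $\psi\in C_c^\infty(\mathbb R^d)$ equal to $1$ on $K$. Then $1_K$ is $\psi$ times finitely many indicators of half-spaces.

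By M. Riesz's theorem on the Hilbert transform, multiplying by the indicator of a half-space preserves the property of having Fourier transform in $L^p(\mathbb R^d)$. So $\hat1_K\in L^p$. Since $\hat1_K=\hat1_K*\hat\psi$,
$$|\hat1_K(k)|^p\le C\int|\hat1_K(\xi)|^p\,|\hat\psi(k-\xi)|\,d\xi,$$
and the right side is summable over $k$.

For case 3, finite perimeter gives $\|1_\Omega(\cdot+h)-1_\Omega\|_2^2\le C|h|$. Take $h$ of length $1/(4R)$ along each coordinate axis. Parseval's identity yields
$$\sum_{R\le|k|_\infty<2R}|\hat1_\Omega(k)|^2\le C/R.$$
By Hölder's inequality, for $p\le2$ the corresponding sum of $p$-th powers is at most $CR^{d-p(d+1)/2}$. So $\hat1_\Omega\in\ell^p$ for all $p>2d/(d+1)$. For $r\ge2$, the inequality $2d/(d+1)<r/(r-1)$ is equivalent to $(d-1)/2d<1/r$. ∎

## 6. Proof of Theorem B

We check the hypotheses of Proposition 4 with $\nu$ the point mass at $\alpha$ and $\ell=1_B$. Lemma 2, with $L=\mathbb Z$, then gives the stated equivalence. Assume that $B$ has centre $0$ and radius $\rho$. Constants depend only on $B$ and $\alpha$.

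**Growth.** The points $k\cdot\alpha$ with $|k|<2R$ are $cR^{-d}$-separated modulo $1$. Hence
$$\sum_{R\le|k|<2R}|D_n(k\cdot\alpha)|^2\le C\sum_{l\ge1}\min(n^2,R^{2d}/l^2)\le CnR^d.\tag{5}$$
The classical Bessel estimate gives $|\hat1_B(k)|\le C(1+|k|)^{-(d+1)/2}$. Summing over dyadic $R$, we get $\|S_n\|_2^2\le Cn$. So (2) holds with $\theta=1/2$.

**Choice of translations.** Put $\delta=M^{-4/5}$, $\tau=\delta/N$ and $h_i=(i\tau,0,\dots,0)$. Here $N$ is large in terms of $M$ and $\eta$.

**Condition (I1).** Since $1_B$ depends on the first coordinate, we can fix $k_0$ with nonzero first coordinate and $\hat1_B(k_0)\ne0$. With $h=h_M$, put
$$g(u)=e(-k_0\cdot u)\big(1_B(u+h)-1_B(u)\big).$$
This function vanishes outside $\Delta(h)$, and $\hat g(k)=(e((k+k_0)\cdot h)-1)\hat1_B(k+k_0)$. Thus $|\hat g(0)|\ge c|h|$, and
$$|\hat g(k)|\le C\min(|h||k|,1)\,|k|^{-(d+1)/2}\qquad(k\ne0).$$

By (5), the $n$-th Birkhoff sum of $g$ has variance at most
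$$Cn\sum_{R\text{ dyadic}}\min(|h|^2R^2,1)/R\le Cn|h|.$$
Its mean has modulus at least $cn|h|$. If (I1) fails, this sum vanishes for $n=\lceil\varepsilon N\rceil$. By Chebyshev's inequality, that has probability at most $C/(\varepsilon M\delta)$.

**Condition (I2).** Let $A=\{u\in\mathbb R^d:\ \big||u|-\rho\big|\le\tau\}$. If $u\in B_i$, then $1_B(u+h_{i-1})\ne1_B(u+h_i)$. So $B_i+h_i$ lies in the projection of $A$ to the torus. Therefore (I2) fails with probability at most
$$2NM\sum_{v\in\Lambda}J(v),\qquad J(v)=\operatorname{vol}(A\cap(A+v)),\tag{6}$$
where $\Lambda=\{q\alpha+k:1\le q\le2N,\ k\in\mathbb Z^d\}$.

By Khintchine's transference principle [C, Chapter V], a badly approximable $\alpha$ satisfies $\operatorname{dist}(q\alpha,\mathbb Z^d)\ge cq^{-1/d}$ for $q\ge1$. So $\Lambda\cup\{0\}$ is $\lambda$-separated, with $\lambda=cN^{-1/d}$. Note that $\tau/\lambda\to0$.

Let $v\in\Lambda$ and $t=|v|$. We may assume $t\le2\rho+2\tau$, since otherwise $J(v)=0$. For $u\in A\cap(A+v)$ we have $\big||u|^2-|u-v|^2\big|\le4\rho\tau$. Thus $y=u\cdot v/t$ satisfies
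$$|y-t/2|\le2\rho\tau/t.$$
On the sphere of radius $s$, the coordinate $y$ pushes surface measure forward to the density $c_ds(s^2-y^2)^{(d-3)/2}$ on $(-s,s)$. We integrate over $|s-\rho|\le\tau$, in two cases.

*Case $d\ge3$, or $d=2$ and $t\le\rho$.* The density is bounded on the relevant range, so $J(v)\le C\tau^2/t$. By separation, at most $CNb^d$ points of $\Lambda$ have $|v|\le b$. Dyadic summation shows that these terms contribute at most $CN\tau^2$ to $\sum J(v)$.

*Case $d=2$ and $t>\rho$.* Now $y$ lies in an interval of length at most $4\tau$, and $s-y$ is within $3\tau$ of $\rho-t/2$. The density is at most $C(s-y)^{-1/2}$, so
$$J(v)\le C\tau^2(|2\rho-t|+\tau)^{-1/2}.$$
For $b\le1$, at most $CN(b+\lambda)$ points of $\Lambda$ have $\big||v|-2\rho\big|\le b$. Sum over dyadic $b\ge\tau$ and use $\lambda=cN^{-1/2}$. These terms contribute at most
$$CN\tau^2(1+\lambda\tau^{-1/2})\le CN\tau^2\delta^{-1/2}.$$

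So (6) is at most $CM\delta^{3/2}$. The probability that (I1) or (I2) fails is therefore at most $C(\varepsilon^{-1}+1)M^{-1/5}$. This is below $\varepsilon/2$ for large $M$. ∎

## 7. Proof of Theorem C

Here a higher derivative supplies the oscillation, as in [FU, §5.1]. It does so at all large times, so ordinary recurrence can replace Lemma 3.

**Step 1: derivative bounds.** There are an integer $j\ge1$, a homogeneous constant-coefficient differential operator $\mathcal L$ of order $j$, and almost everywhere positive functions $\rho,\omega$ such that:

- $\operatorname{ess\,inf}\rho=0$, $\int\omega=\infty$ and $\omega\ge c\rho^{-j}$;
- $\mathcal L\varphi\ge\omega-C$;
- on the cube $x+[0,\rho(x)]^d$, the function $\varphi$ is $C^{j+1}$ and $|D^{j+1}\varphi|\le C\omega(x)/\rho(x)$.

In case 1, take $j=2$ if $c_0c_1>0$, and $j=1$ otherwise. The $j$-th derivatives of the nonzero singular terms then have a common sign. Let $\mathcal L=\pm d^j/dx^j$ with that sign, and let $\omega$ be the sum of their absolute values. If $c_0c_1\ne0$, take $\rho(x)=\min(x,1-x)/2$. Otherwise we may assume $c_0=0$, after reflecting the circle, and take $\rho(x)=(1-x)/2$.

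In case 2, take an even $j\ge d$. We have
$$\nabla^2|x|^{-s}=s(s+2-d)|x|^{-s-2},\qquad\nabla^2(-\log|x|)=(2-d)|x|^{-2}.$$
As $d-a$ is not an even integer, $(\nabla^2)^{j/2}\psi_a(|x|)$ is a nonzero multiple of $|x|^{-a-j}$. Take $\mathcal L=\pm(\nabla^2)^{j/2}$, $\omega=c\operatorname{dist}(x,0)^{-a-j}$ and $\rho=\operatorname{dist}(x,0)/(2\sqrt d)$.

**Step 2: oscillation.** Put $\rho_n=\min_{0\le k<n}\rho(T^kx)$ and $\omega_n=\sum_{0\le k<n}\omega(T^kx)$. By the ergodic theorem, almost every $x$ has $\rho_n\to0$ and $\omega_n/n\to\infty$. For such $x$ and large $n$,
$$\omega_n\ge c\rho_n^{-j},\qquad\mathcal LS_n(x)\ge\omega_n/2,\qquad|D^{j+1}S_n|\le C\omega_n/\rho_n\ \text{ on }x+[0,\rho_n]^d.$$

Let $P_n$ be the Taylor polynomial of degree $j$ at $0$ of $u\mapsto S_n(x+u)-S_n(x)$. Equivalence of norms on polynomials of degree at most $j$, applied to $z\mapsto P_n(sz)$, gives
$$\max_{[0,s]^d}|P_n|\ge c\,\omega_ns^j.$$
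Fix a small $\kappa>0$, and choose $s_n$ so that this maximum equals $\kappa$. Then $\omega_ns_n^j\le C\kappa$, so $s_n/\rho_n\le C\kappa^{1/j}\le1$. In particular $s_n\to0$.

On $[0,1]^d$ define $Z_n(z)=S_n(x+s_nz)-S_n(x)$. By Taylor's theorem, the $C^1$ distance between $Z_n$ and $P_n(s_n\,\cdot)$ is at most
$$C\omega_ns_n^{j+1}/\rho_n\le C\kappa^{1+1/j}\le\kappa/2,$$
provided $\kappa$ is small enough, independently of $n$. So the $Z_n$ are uniformly Lipschitz, with $Z_n(0)=0$ and $\kappa/2\le\max|Z_n|\le2\kappa$.

**Step 3: recurrence.** Let $F$ be smoothed, and put
$$\beta(x,s)=\int_{[0,1]^d}\|F_{x+sz}-F_x\|\,dz.$$
By the theorems of Lebesgue and Egorov, $\beta(x,s)\to0$ as $s\to0$, uniformly on some set $G\subset X_F$ of positive measure.

Atkinson's theorem [A] states that an integrable real cocycle of mean zero over an ergodic probability-preserving map gives a conservative skew product. Apply it to $G\times[0,1]$. For almost every $x\in G$, there are infinitely many $n$ with $T^nx\in G$ and $|S_n(x)|\le1$.

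Along a subsequence of these times, $Z_n$ converges uniformly to a continuous nonconstant function $Z$. Apply Lemma 1 with $y=x+s_nz$ and $a=Z_n(z)$, and integrate in $z$:
$$\int_{[0,1]^d}\|F_x(\cdot+Z_n(z))-F_x\|\,dz\le\beta(x,s_n)+e^{1+2\kappa}\beta(T^nx,s_n)\longrightarrow0.$$
By continuity, every value of $Z$ is a period of $F_x$. These values fill a nondegenerate interval, so $F_x$ is constant.

Thus every smoothed $F$ is constant in $t$ for a set of $x$ of positive measure. By $(*)$, $\operatorname{Per}=\mathbb R$. Every bounded invariant function therefore depends only on $x$, and is constant because $T$ is ergodic. ∎
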